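\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{intro_thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\calX}{\mathcal X}
\newcommand{\calP}{\mathcal P}
\newcommand{\calH}{\mathcal H}
\newcommand{\calE}{\mathcal E}
\newcommand{\calB}{\mathcal B}
\newcommand{\calK}{\mathcal K}
\newcommand{\calA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Id}{\mathrm{Id}}
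\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Integrability and superrigidity for measurable cocycles]{Integrability and superrigidity for measurable cocycles of Kazhdan Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-compact simple Lie group with finite centre and property (T), or a lattice in such a group, acting ergodically on a probability space. We prove that every measurable cocycle of $\Gamma$ into the isometries of a complete separable metric space admits a section with square-integrable displacement. We deduce cocycle superrigidity for $\mathrm{Sp}(n,1)$, $\mathrm F_4^{-20}$ and their lattices, over all local fields and with no hypothesis on the cocycle. Earlier results for these groups assumed square-integrability.

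Superrigidity also holds in infinite dimension. Every measurable cocycle of $\Gamma$ into $\PU(p,\infty)$ is finitely reducible, and so is every cocycle by invertible operators which are orthogonal modulo Hilbert--Schmidt operators.
\end{abstract}

\maketitle

\section{Introduction}

Superrigidity for measurable cocycles goes back to Zimmer \cite{Zim80,Zim84}, who generalized the theorem of Margulis \cite{Mar91} from representations of higher rank lattices to Zariski dense cocycles over probability measure preserving actions. Much of the strength of his theorem lies in the fact that the cocycle is only assumed to be measurable. Fisher and Margulis \cite{FM03} later removed Zariski density, at the price of an integrability condition.

In rank one, the lattices of $\mathrm{Sp}(n,1)$, $n\geq2$, and of $\mathrm F_4^{-20}$ are superrigid by the work of Corlette \cite{Cor92} and of Gromov and Schoen \cite{GS92}. Cocycles of these groups were studied by Corlette and Zimmer \cite{CZ94}, and then by Fisher and Hitchman \cite{FH06}, who announced a general statement and proved a special case of it. Both papers assume that the cocycle is square-integrable. The assumption is built into the method, since a harmonic map is found by deforming a map of finite energy. It is a serious restriction in measured group theory, where cocycles come with no bounds (see \cite{Fur11,BFS13}). To our knowledge, the validity of Zimmer's theorem for these groups has remained open.

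Less is known for targets of infinite dimension. Duchesne \cite{Duc15} proved superrigidity for actions of cocompact Kazhdan lattices on symmetric spaces of finite rank, such as the space $\calX(p,\infty)$ of $\PU(p,\infty)$, in the absence of fixed points at infinity. For complex hyperbolic lattices, which are not superrigid, Duchesne, L\'ecureux and Pozzetti \cite{DLP} considered maximal representations. Sarti and Savini \cite{SS22,SS} considered maximal cocycles. They showed in \cite[Theorem 3]{SS} that a maximal cocycle into $\PU(p,\infty)$ with a suitable boundary map is \emph{finitely reducible}. We use this term to mean that a cohomologous cocycle preserves a finite dimensional subspace $\calX(p,q)$.

Some hypothesis is needed in such a statement, because $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ have irreducible actions on hyperbolic spaces of infinite dimension \cite{MP14,Mon20}. We show that for all the other simple Lie groups no hypothesis is needed, in finite or in infinite dimension.

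Throughout the paper $G$ is a connected non-compact simple Lie group with finite centre and property (T). Thus $G$ has real rank at least two, or it is locally isomorphic to $\mathrm{Sp}(n,1)$ with $n\geq2$, or to $\mathrm F_4^{-20}$. In these three cases we set $s(G)=\infty$, $s(G)=4$ and $s(G)=12$, respectively. We denote by $\Gamma$ either $G$ or a lattice in $G$, uniform or not, and by $(\Omega,\mu)$ a standard Borel probability space with an ergodic measure preserving $\Gamma$-action. Our first result says that integrability is automatic, whatever the target.

\begin{intro_thm}\label{thm:int}
Let $Y$ be a complete separable metric space and let $\sigma:\Gamma\times\Omega\to\Isom(Y)$ be a measurable cocycle. For every $1\leq s<s(G)$ there is a measurable map $f:\Omega\to Y$ such that
\[
\int_\Omega d\big(\sigma(\gamma,\omega)f(\omega),f(\gamma\omega)\big)^s\,d\mu(\omega)
\]
is finite for all $\gamma\in\Gamma$, and bounded on compact subsets of $\Gamma$.
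\end{intro_thm}

The proof compares two exponents. In quaternionic hyperbolic space the sphere of radius $r$ has intrinsic diameter $O(e^r)$, while averaging over it contracts functions of mean zero by $O(e^{-2r})$. So the rare places where a section has a very large displacement can be bypassed along a large sphere, and a majority vote over that sphere repairs the section.

With Theorem \ref{thm:int} at hand we can use harmonic maps. Let $X$ be the symmetric space of $G$ and let $\calH$ be a separable real Hilbert space. We denote by $\calP$ the symmetric space of positive invertible operators $x$ on $\calH$ such that $x-\Id$ is Hilbert--Schmidt. It has infinite rank. Up to rescaling the factors, its totally geodesic subspaces include $\calX(p,\infty)$ and all finite dimensional symmetric spaces of non-compact type.

\begin{intro_thm}\label{thm:geo}
Let $\calX$ be a closed totally geodesic subspace of $\calP$ or a locally finite Euclidean building. For every measurable cocycle $\sigma:\Gamma\times\Omega\to\Isom(\calX)$ there is a measurable family of totally geodesic maps $u_\omega:X\to\calX$ such that
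\[
u_{\gamma\omega}(\gamma x)=\sigma(\gamma,\omega)u_\omega(x)
\]
for every $\gamma\in\Gamma$, almost every $\omega\in\Omega$ and every $x\in X$. If $\calX$ is a building, each $u_\omega$ is constant.
\end{intro_thm}

The use of leafwise harmonic maps comes from \cite{Gro91,CZ94}, and our Bochner formula is the non-linear version of Matsushima's formula \cite{Mat62} developed in \cite{MSY93,JY93}. The additional difficulty is to find a minimum of the energy when the target is not locally compact and the cocycle may fix points at infinity. We prove that the energy lies in a discrete set, up to an error which is quadratic in the second fundamental form. As in the method of \L ojasiewicz and Simon \cite{Sim83}, this forces a suitable minimizing sequence to converge.

Theorem \ref{thm:geo} has the following algebraic form. We write $\widetilde G$ for the universal cover of $G$, and $\tilde\gamma$ for a lift of $\gamma$.

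\begin{intro_thm}\label{thm:alg}
Let $\sigma:\Gamma\times\Omega\to H$ be a measurable cocycle.
\begin{itemize}
\item[(i)] If $H$ is a closed subgroup of $\GL_d(k)$, where $k$ is a non-Archimedean local field, then $\sigma$ is cohomologous to a cocycle with values in a compact subgroup.
\item[(ii)] If $H$ is the group of real points of a reductive algebraic group, there are a continuous homomorphism $\rho:\widetilde G\to H$, a compact subgroup $C<H$ centralizing its image, and a cocycle $\sigma'$ cohomologous to $\sigma$ such that $\sigma'(\gamma,\omega)\in\rho(\tilde\gamma)C$ for every $\gamma$ and almost every $\omega$.
\item[(iii)] If in \textup{(ii)} the algebraic group is connected, adjoint and simple, $H$ is not compact and $\sigma$ is Zariski dense, then $\sigma$ is cohomologous to the restriction of a continuous homomorphism $G\to H$.
\end{itemize}
\end{intro_thm}

Parts (i) and (iii) extend Zimmer's theorem to $\mathrm{Sp}(n,1)$ and $\mathrm F_4^{-20}$. Part (ii) applies to $\GL_d(\R)$ and $\GL_d(\mathbb C)$, and gives the conclusion of \cite{FM03} without integrability. For the infinite dimensional statement, let $\GL_{\mathrm{HS}}(\calH)$ be the group of bounded invertible operators $g$ such that $gg^*-\Id$ is Hilbert--Schmidt.

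\begin{intro_thm}\label{thm:red}
Let $H$ be $\PU(p,\infty)$, its real or quaternionic analogue, or $\GL_{\mathrm{HS}}(\calH)$. Every measurable cocycle $\sigma:\Gamma\times\Omega\to H$ is cohomologous to a cocycle $\sigma'$ with $\sigma'(\gamma,\omega)\in\rho(\tilde\gamma)C$. Here $\rho$ is a finite dimensional representation of $\widetilde G$, extended by the identity on the orthogonal complement, and $C$ consists of (classes of) Hilbert space isometries commuting with $\rho$. In particular, every measurable cocycle into $\PU(p,\infty)$ is finitely reducible.
\end{intro_thm}

When $\Omega$ is a point, this extends the result of \cite{Duc15} to non-uniform lattices, to infinite rank and to actions with fixed points at infinity.

\medskip
\paragraph{\textbf{Plan of the paper.}} Section \ref{sec:int} deals with integrability. We fix the notation for cocycles (Section \ref{sec:coc}), prove an inequality for spherical averages (Section \ref{sec:sph}) and deduce Theorem \ref{thm:int} (Section \ref{sec:pfint}).

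Section \ref{sec:geo} deals with totally geodesic families. We recall what we need about harmonic maps (Section \ref{sec:harm}) and solve an equivariant Dirichlet problem (Section \ref{sec:fam}). The Bochner formula (Section \ref{sec:boch}) and the quantization of the energy (Section \ref{sec:quant}) then lead to Theorem \ref{thm:geo} (Section \ref{sec:pfgeo}).

Theorems \ref{thm:alg} and \ref{thm:red} are proved in Section \ref{sec:cons}.

\section{Existence of integrable sections}\label{sec:int}

In this section we prove Theorem \ref{thm:int}. We write $X=G/K$, with base point $o$ and Cartan decomposition $\fg=\fk\oplus\fp$. In rank one the metric is normalized to have curvature in $[-4,-1]$. We set $|g|=d(o,go)$ and $G_r=\{g:|g|\leq r\}$, so that $G_rG_{r'}=G_{r+r'}$. The letter $C$ denotes constants which may change from line to line.

\subsection{Measurable cocycles and sections}\label{sec:coc}

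\begin{defn}
A measurable map $\sigma:\Gamma\times\Omega\to H$ into a standard Borel group is a \emph{measurable cocycle} if $\sigma(gh,\omega)=\sigma(g,h\omega)\sigma(h,\omega)$ for all $g,h$ and almost every $\omega$. The cocycles \emph{cohomologous} to $\sigma$ are those of the form $\phi(g\omega)^{-1}\sigma(g,\omega)\phi(\omega)$, with $\phi:\Omega\to H$ measurable. If $H$ is algebraic, $\sigma$ is \emph{Zariski dense} when no cohomologous cocycle takes values in a proper algebraic subgroup.
\end{defn}

Let $H=\Isom(Y)$, with the topology of pointwise convergence. A \emph{section} is a measurable map $f:\Omega\to Y$, up to null sets. The group $\Gamma$ acts on sections and on real functions by
\[
(gf)(\omega)=\sigma(g,g^{-1}\omega)f(g^{-1}\omega),\qquad (\pi(g)\phi)(\omega)=\phi(g^{-1}\omega).
\]
The pointwise distance $d(f,f')$ is a function on $\Omega$, and $d(gf,gf')=\pi(g)d(f,f')$.

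\begin{oss}\label{rem:ind}
It is enough to prove Theorems \ref{thm:int} and \ref{thm:geo} for $\Gamma=G$. Indeed, if $\Gamma$ is a lattice, $G$ acts ergodically on the probability space $\Gamma\backslash(G\times\Omega)$ by $g[h,\omega]=[hg^{-1},\omega]$, and $\sigma$ induces a cocycle over this action. Its sections are the maps $F:G\times\Omega\to Y$ with $F(\gamma h,\gamma\omega)=\sigma(\gamma,\omega)F(h,\omega)$, and $(gF)(h,\omega)=F(hg,\omega)$.

If $F$ satisfies Theorem \ref{thm:int}, then $F(h,\cdot)$ and $F(h',\cdot)$ are at finite $L^s$-distance for almost every $(h,h')$. This equivalence relation on $G$ therefore has a conull class. For almost every $h$ the coset $\Gamma h$ lies in that class, and then $f=F(h,\cdot)$ satisfies Theorem \ref{thm:int} for $\sigma$. If $\hat u_{(h,\omega)}$ satisfies Theorem \ref{thm:geo}, then $u_\omega(x)=\hat u_{(h,\omega)}(h^{-1}x)$ is essentially independent of $h$ and satisfies Theorem \ref{thm:geo} for $\sigma$.
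\end{oss}

From now until Section \ref{sec:cons} we assume that $\Gamma=G$. We fix $s$ with $2\leq s<s(G)$. For $t>0$ we use the truncated metric $d_t=\min(d,t)$, and we define
\[
E_t(f)=\sup_{g\in G_1}\|d_t(f,gf)\|_s,\qquad \psi_{f,t}=\frac1{\vol(G_1)}\int_{G_2}d_t(f,vf)\,dv .
\]
The function $g\mapsto\|d_t(f,gf)\|_s$ is subadditive. Hence, with $c_0=\vol(G_2)/\vol(G_1)$,
\begin{equation}\label{eq:psi}
\|\psi_{f,t}\|_s\leq2c_0E_t(f).
\end{equation}
Averaging $d_t(gf,hf)\leq d_t(gf,gvf)+d_t(hf,gvf)$ over $v\in G_1$, we get
\begin{equation}\label{eq:haj}
d_t(gf,hf)\leq\pi(g)\psi_{f,t}+\pi(h)\psi_{f,t}\qquad\text{whenever }d(go,ho)\leq1 .
\end{equation}
Thus $\psi_{f,t}$ plays the role of a gradient, as in Haj\l asz's approach to Sobolev spaces \cite{Haj96}.

\subsection{Spheres and spherical averages}\label{sec:sph}

We need two classical facts. The first is geometric. In rank one it comes from the horizontal curves which also appear in Pansu's work on $L^p$-cohomology \cite{Pan89}.

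\begin{lemma}\label{lem:sphere}
For $r\geq1$, the sphere of radius $r$ in $X$ has diameter at most $Ce^r$ for its path metric if $G$ has rank one, and at most $Cr$ otherwise.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset\fp$ be a maximal abelian subspace, let $\mathfrak m$ be its centralizer in $\fk$, and put $\fk_\alpha=\fk\cap(\fg_\alpha+\fg_{-\alpha})$ for each root $\alpha$. Let $S$ be the set of elements $\exp Z$ with $|Z|\leq1$ and $Z\in\mathfrak m\oplus\fk_\alpha$, where $\alpha$ is any root in higher rank and a short root in rank one. These subspaces generate the Lie algebra $\fk$; in rank one this follows from $[\fg_\alpha,\fg_\alpha]=\fg_{2\alpha}$. As $K$ is compact and connected, Baire's theorem gives $K=S^j$ for some $j$.

In rank one, let $a\in\mathfrak a$ be a unit vector and $x=\exp(ra)o$. Since $|\alpha(a)|=1$, we have $|\mathrm{Ad}(\exp(-ra))Z|\leq Ce^r$. So the curve $\exp(\tau Z)x$, $0\leq\tau\leq1$, has length at most $Ce^r$. The group $K$ is transitive on the sphere, and the claim follows.

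In higher rank, the sphere meets the flat $\exp(\mathfrak a)o$ in a round sphere of diameter $\pi r$, which intersects every $K$-orbit in the sphere. Each element of $S$ fixes a point of this round sphere, because $\ker\alpha\neq0$. Hence it moves every point of the round sphere by at most $2\pi r$ in the path metric, and the claim follows again.
\end{proof}

The second fact is a quantitative form of property (T). Let $\nu_g$ be the law of $kgk'$, where $k,k'$ are independent and uniformly distributed in $K$.

\begin{thm}[Kostant \cite{Kos69}, Cowling \cite{Cow79}]\label{thm:decay}
There are $C,\theta>0$ such that $\|\pi_0(\nu_g)\|\leq Ce^{-\theta|g|}$ for every $g\in G$ and every unitary representation $\pi_0$ of $G$ without non-zero invariant vectors. One can take $\theta=2$ for $\mathrm{Sp}(n,1)$ and $\theta=6$ for $\mathrm F_4^{-20}$.
\end{thm}

The last two values are the differences between the half-sum of the positive roots, namely $2n+1$ and $11$, and the end of the spherical complementary series, namely $2n-1$ and $5$. By ergodicity the theorem applies to the functions of mean zero in $L^2(\Omega)$. Interpolation with the trivial bound on $L^\infty(\Omega)$ gives
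\begin{equation}\label{eq:decay}
\Big\|\pi(\nu_g)\phi-\int\phi\,d\mu\Big\|_s\leq Ce^{-2\theta|g|/s}\|\phi\|_s .
\end{equation}

\begin{prop}\label{prop:avg}
There is an integer $m$, depending only on $G$, with the following property. For every $\eta>0$ there are a compactly supported probability measure $\nu$ on $G$ and a constant $M$ such that
\begin{itemize}
\item[(i)] $|g_*\nu(A)-\nu(A)|\leq1/4$ for all $g\in G_{1/m}$ and all Borel sets $A\subset G$;
\item[(ii)] $\|\pi(\nu)\phi-\int\phi\,d\mu\|_s\leq\eta\|\phi\|_s$ for all $\phi\in L^s(\Omega)$;
\item[(iii)] for every section $f$ and every $t>0$,
\[
\Big\|\iint d_t(gf,hf)\,d\nu(g)\,d\nu(h)\Big\|_s\leq\eta\|\psi_{f,t}\|_s+M\|\psi_{f,t}\|_1 .
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $\nu^0$ be the normalized Haar measure on $G_1$, and choose $m$ so that (i) holds for $\nu^0$. Take $\nu=\nu^0*\nu_a$, where $|a|=r$ is large. Then (i) holds for $\nu$. Moreover $\nu$ is bi-$K$-invariant and supported in the shell $r-1\leq|g|\leq r+1$, so (ii) follows from \eqref{eq:decay}.

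Let $g,h$ lie in the shell. By Lemma \ref{lem:sphere} there are $g=g_1,\dots,g_\ell=h$ in the shell with $d(g_io,g_{i+1}o)\leq1$ and $\ell\leq\ell(r)$, where $\ell(r)=Ce^r$ in rank one and $\ell(r)=Cr$ otherwise. For all $k,k_1,\dots,k_\ell\in K$, inequality \eqref{eq:haj} gives
\[
d_t(kgk_1f,khk_\ell f)\leq2\sum_{i=1}^\ell\pi(kg_ik_i)\psi_{f,t}.
\]
We integrate over $k,k_1,\dots,k_\ell$ and apply \eqref{eq:decay}:
\[
\Big\|\iiint_{K^3}d_t(kgk'f,khk''f)\,dk\,dk'\,dk''\Big\|_s\leq2\ell(r)\Big(\|\psi_{f,t}\|_1+Ce^{-2\theta(r-1)/s}\|\psi_{f,t}\|_s\Big).
\]
By bi-$K$-invariance, the average of the function on the left with respect to $d\nu(g)\,d\nu(h)$ is the function appearing in (iii). Minkowski's inequality gives the same bound for it. Finally $\ell(r)e^{-2\theta r/s}\to0$; in rank one this is the condition $s<2\theta=s(G)$.
\end{proof}

\subsection{Proof of integrability}\label{sec:pfint}

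We first describe the majority vote. Let $\nu$ be as in Proposition \ref{prop:avg} and let $f$ be a section. For $\omega\in\Omega$ and $y\in Y$ put
\[
R(\omega,y)=\min\Big\{R\geq0:\ \nu\{g:d(gf(\omega),y)\leq R\}\geq\tfrac23\Big\},\qquad R_f(\omega)=\inf_{y\in Y}R(\omega,y).
\]
The function $R$ is measurable in $\omega$ and $1$-Lipschitz in $y$. Using a dense sequence of $Y$, we choose a section $f^\sharp$ such that $R(\omega,f^\sharp(\omega))\leq R_f(\omega)+1$.

\begin{lemma}\label{lem:vote}
For all $t>0$ we have $E_t(f^\sharp)\leq6m\eta\|\psi_{f,t}\|_s+6mM\|\psi_{f,t}\|_1+2m$.
\end{lemma}

\begin{proof}
For every $y$, the set of those $g$ with $d(gf(\omega),y)\geq R_f(\omega)$ has $\nu$-measure at least $1/3$. Taking $y=hf(\omega)$ and integrating over $h$, we find
\[
\min(R_f,t)\leq3\iint d_t(gf,hf)\,d\nu(g)\,d\nu(h).
\]
Let $v\in G_{1/m}$. At almost every $\omega$, the set $\{g:d(gf,f^\sharp)\leq R_f+1\}$ has $\nu$-measure at least $2/3$, and the set $\{g:d(gf,vf^\sharp)\leq\pi(v)R_f+1\}$ has $v_*\nu$-measure at least $2/3$. By Proposition \ref{prop:avg}(i) the two sets meet, so that
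\[
d(f^\sharp,vf^\sharp)\leq R_f+\pi(v)R_f+2 .
\]
We truncate at $t$, apply Proposition \ref{prop:avg}(iii) and use $G_1=(G_{1/m})^m$.
\end{proof}

The large constant $M$ multiplies only an $L^1$-norm. We will control this term by keeping all our sections equal to a fixed one outside a small set.

\begin{proof}[Proof of Theorem \ref{thm:int}]
Choose $\eta\leq1/24$ with $12mc_0\eta\leq1/4$, and let $\nu$ and $M$ be given by Proposition \ref{prop:avg}. Then choose $0<\epsilon\leq1/12$ with $12mc_0M\sqrt{3\epsilon}\leq1/4$. Fix any section $f_0$, and let $\mathcal S$ be the set of sections $f$ with $\mu\{f\neq f_0\}\leq\epsilon$. The constants below may depend on these choices, but not on $f$, $t$ or $j$.

\emph{Step 1: the vote contracts the energy.} Choose $T_0$ so that $d(f_0,vf_0)(\omega)\leq T_0$ outside a subset of $G_2\times\Omega$ of normalized measure at most $\epsilon$. If $f\in\mathcal S$, then $d(f,vf)(\omega)\leq T_0$ outside a subset of normalized measure at most $3\epsilon$. The Cauchy--Schwarz inequality gives
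\[
\|\psi_{f,t}\|_1\leq c_0\big(T_0+2\sqrt{3\epsilon}\,E_t(f)\big).
\]
Together with \eqref{eq:psi} and Lemma \ref{lem:vote}, this yields $E_t(f^\sharp)\leq\frac12E_t(f)+C$ for all $t>0$.

\emph{Step 2: returning to $\mathcal S$.} Choose $T$ so large that
\[
A_1=\big\{\omega:\ \nu\{g:d(gf_0,f_0)(\omega)>T\}>1/6\big\}
\]
has measure at most $\epsilon/2$. For $f\in\mathcal S$ put $A=\{f\neq f_0\}$ and $A_2=\{\pi(\nu)1_A>1/6\}$. On $A_2$ the function $\pi(\nu)1_A$ exceeds its mean by at least $1/12$. By Proposition \ref{prop:avg}(ii) and Chebyshev's inequality, $\mu(A_2)\leq(12\eta)^s\epsilon\leq\epsilon/2$.

Outside $A_1\cup A_2$ we have $\nu\{g:d(gf,f_0)\leq T\}\geq2/3$. There $R_f\leq T$, and so $d(f^\sharp,f_0)\leq2T+1$. Define $f^\flat$ to be $f_0$ where $d(f^\sharp,f_0)\leq2T+1$, and $f^\sharp$ elsewhere. Then $f^\flat\in\mathcal S$ and $d(f^\flat,f^\sharp)\leq2T+1$. Therefore
\[
E_t(f^\flat)\leq\tfrac12E_t(f)+C\qquad\text{for all }t>0 .
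\]
Set $f_{j+1}=f_j^\flat$. Since $E_t(f_0)\leq t$, we have $E_t(f_j)\leq2^{-j}t+2C$. In particular
\begin{equation}\label{eq:fj}
E_{2^j}(f_j)\leq C,\qquad E_{2^j}(f_{j+1})\leq C .
\end{equation}

\emph{Step 3: passing to the limit.} Let $t=2^j$ and $\phi=d_t(f_j,f_{j+1})$. The triangle inequality gives
\[
|\pi(g)\phi-\phi|\leq d_t(f_j,gf_j)+d_t(f_{j+1},gf_{j+1}).
\]
As $\nu$ has compact support, \eqref{eq:fj} implies $\|\pi(\nu)\phi-\phi\|_s\leq C$. The function $\phi$ vanishes outside a set of measure $2\epsilon$, so $\int\phi\,d\mu\leq\sqrt{2\epsilon}\|\phi\|_s$. Hence $\|\phi\|_s\leq C+(\eta+\sqrt{2\epsilon})\|\phi\|_s$. Since $\eta+\sqrt{2\epsilon}<1/2$, we obtain
\[
\mu\{d(f_j,f_{j+1})\geq2^j\}\leq C2^{-js}.
\]
Define $h_0=f_0$, and let $h_{j+1}$ be equal to $h_j$ where $d(f_j,f_{j+1})<2^j$, and to $f_{j+1}$ elsewhere. By induction $d(h_j,f_j)\leq2^j$. By the Borel--Cantelli lemma the sequence $h_j(\omega)$ is eventually constant for almost every $\omega$, and its limit $h$ satisfies $\mu\{h\neq h_j\}\leq C2^{-js}$. For $g\in G_1$ we conclude from \eqref{eq:fj} that
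\[
\mu\{d(h,gh)\geq3\cdot2^j\}\leq\mu\{d(f_j,gf_j)\geq2^j\}+2\mu\{h\neq h_j\}\leq C2^{-js}.
\]
So for every $1\leq s'<s$ the norm $\|d(h,gh)\|_{s'}$ is bounded on $G_1$, and by subadditivity on every compact set. Since $s$ can be any number in $[2,s(G))$, the theorem follows.
\end{proof}

\section{Existence of totally geodesic families}\label{sec:geo}

We now turn to Theorem \ref{thm:geo}. We lower the energy of an equivariant family by solving a Dirichlet problem on the cylinder $X\times I$, where $I=(-1,1)$, and passing to a suitable slice. This takes the place of the heat flow and only requires the interior regularity of harmonic maps.

\subsection{Symmetric spaces, buildings and harmonic maps}\label{sec:harm}

The group $\GL_{\mathrm{HS}}(\calH)$ acts transitively on $\calP$ by $g\cdot x=gxg^*$. We identify a symmetric Hilbert--Schmidt operator $a$ with the tangent vector to the curve $e^{ta}\cdot\Id$. The Hilbert--Schmidt norm then defines an invariant Riemannian metric, for which $\calP$ is a complete separable CAT(0)-space \cite{Lar07}, \cite[Section 2]{DLP}. Its curvature tensor is parallel, and
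\begin{equation}\label{eq:curv}
R(a,b)c=-[[a,b],c],\qquad\langle R(a,b)c,d\rangle=\langle[a,b],[c,d]\rangle_{\mathrm{HS}} .
\end{equation}
The same holds for every closed totally geodesic subspace $\calX\subset\calP$. We call this the \emph{Riemannian case}. The first formula also gives the curvature $R^X$ of $X$. We define $\lambda>0$ by $\mathrm{Ric}^X=-\lambda\,\Id$.

We use the Sobolev maps of Korevaar and Schoen \cite{KS93} from a Riemannian domain to a complete CAT(0)-space. The energy density $|dU|^2$ is normalized to agree with the usual one for smooth maps. We need the following facts.

\begin{itemize}
\item[(H1)] The energy is convex, and lower semicontinuous under $L^2$-convergence. A Sobolev map $U$ on $X\times I$ is absolutely continuous on almost every segment $\{x\}\times I$, with speed $|\partial_tU|$. Writing $u^t=U(\cdot,t)$, we have $|dU|^2=|du^t|^2+|\partial_tU|^2$ \cite[Sections 1.6, 1.9, 2.2, 2.3]{KS93}.
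\item[(H2)] The barycentre is $1$-Lipschitz for the $L^1$-Wasserstein distance \cite[Theorem 6.3]{Stu03}. The energy is defined by squared difference quotients. Hence the pointwise barycentre of a family of maps has energy density at most the average of their energy densities.
\item[(H3)] On a ball, the Dirichlet problem has a unique energy minimizing solution. Replacing a Sobolev map on the ball by this solution gives a Sobolev map, its \emph{harmonic replacement}. Among maps of bounded energy, the replacement depends continuously on the map in $L^2$. Locally minimizing maps, which we call \emph{harmonic}, are locally Lipschitz \cite[Sections 1.12, 2.2, 2.4]{KS93}.
\end{itemize}

In the Riemannian case harmonic maps are smooth (compare \cite{Duc15}). Indeed, in a chart $U$ is a Lipschitz weak solution of the harmonic map equation, so $\Delta U$ is locally bounded. One then applies the scalar Schauder estimates to $\langle U,v\rangle$, uniformly over unit vectors $v$, and iterates.

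For buildings there is the following substitute. A point is \emph{regular} for $U$ if some neighbourhood of it is mapped into a subset isometric to a convex subset of a Euclidean space.

\begin{thm}[{Gromov--Schoen \cite[Theorem 6.4]{GS92}}]\label{thm:GS}
Let $U$ be a harmonic map from a Riemannian domain to a locally finite Euclidean building. The non-regular points form a closed set of Hausdorff codimension at least two, outside of which $U$ is locally a smooth harmonic map into a Euclidean space. On each compact subdomain there are Lipschitz functions $0\leq\vartheta_i\leq1$ which vanish near this set, tend to $1$ outside it, and satisfy $\int|\nabla dU|\,|\nabla\vartheta_i|\to0$.
\end{thm}

For buildings all pointwise computations take place on the regular set, where the curvature and the brackets in \eqref{eq:curv} are understood to be zero. In the Riemannian case we set $\vartheta_i=1$.

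\subsection{Equivariant families}\label{sec:fam}

\begin{defn}
An \emph{equivariant family} is a measurable map $u:\Omega\times X\to\calX$, up to null sets, such that $u_{g\omega}(gx)=\sigma(g,\omega)u_\omega(x)$ for every $g$ and almost every $(\omega,x)$. Families on $X\times I$ and $X\times\R$ are defined in the same way, with $G$ acting trivially on the second factor.
\end{defn}

If $F$ is a $G$-invariant function on $\Omega\times X$, the integral $\int F(\omega,x)\,d\mu(\omega)$, when defined, is essentially independent of $x$. We denote it by $\E F$, and we set
\[
\calE(u)=\E|du|^2,\qquad\calB(u)=\E|\nabla du|^2,\qquad D(u,v)^2=\E\,d(u,v)^2 .
\]
Here $\calE(u)=\infty$ unless almost every $u_\omega$ is locally Sobolev. The families at finite distance $D$ from a given one form a complete CAT(0)-space, with pointwise geodesics. On it $\calE$ is convex and lower semicontinuous, by (H1) and Fatou's lemma.

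The next lemma is the only place where Theorem \ref{thm:int} is used.

\begin{lemma}\label{lem:finite}
There is an equivariant family of finite energy.
\end{lemma}

\begin{proof}
Let $f$ be given by Theorem \ref{thm:int} with $s=2$. Let $\kappa\geq0$ be a Lipschitz function on $[0,\infty)$, supported in $[0,1]$, with $\int_G\kappa(|g|)\,dg=1$. Define $u_\omega(x)$ as the barycentre of the image of the measure $\kappa(d(go,x))\,dg$ under $g\mapsto gf(\omega)$. This family is equivariant. By (H2), the Lipschitz constant of $u_\omega$ on $B(o,1)$ is at most $C\int_{G_2}d(f,gf)(\omega)\,dg$, and this function lies in $L^2(\Omega)$.
\end{proof}

\begin{lemma}\label{lem:cyl}
Let $\calE(u)<\infty$. There is an equivariant family $U$ of harmonic maps $X\times I\to\calX$ such that, setting $u^t=U(\cdot,t)$ and $\calK=\int_I\E|\partial_tU|^2\,dt$, we have
\begin{equation}\label{eq:cyl}
\calK+\int_I\calE(u^t)\,dt\leq2\calE(u),\qquad D(u,u^t)^2\leq2\calK\quad\text{for almost every }t .
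\end{equation}
\end{lemma}

\begin{proof}
Consider the equivariant families of locally Sobolev maps on $X\times\R$ which equal $u$ for $|t|\geq1$, and the functional $\calA(U)=\int_I\E|dU|^2\,dt$. The family which is constant in $t$ has $\calA=2\calE(u)$. By (H1), every competitor satisfies the second inequality of \eqref{eq:cyl}. So the sublevel sets of $\calA$ are bounded, closed and convex for the metric $(\int_ID^2\,dt)^{1/2}$. In a complete CAT(0)-space, nested non-empty sets of this kind have a common point \cite[Theorem 14]{Mon06}. Thus $\calA$ has a minimizer $U$, which satisfies \eqref{eq:cyl}.

It remains to see that almost every $U_\omega$ is harmonic. Fix $t_0\in I$ and $0<r<1-|t_0|$. For $y\in X$ let $U^y_\omega$ be the harmonic replacement of $U_\omega$ on the ball of centre $(y,t_0)$ and radius $r$. By (H3) it depends measurably on $(\omega,y)$. Let $U'_\omega(x,t)$ be the barycentre of the points $U^y_\omega(x,t)$, where $y$ is uniformly distributed in $B(x,2)$. The family $U'$ is equivariant and equals $u$ for $|t|\geq1$.

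We have $U^y_\omega(x,t)=U_\omega(x,t)$ when $d(x,y)\geq1$. So for $x$ near a point $x_0$ the barycentre can equally be taken over the fixed ball $B(x_0,2)$. By (H2), $U'$ is a competitor and
\[
\calA(U')\leq\calA(U)+\frac1{\vol B(o,2)}\int_Xk(x,y)\,dy,
\]
where
\[
k(x,y)=\int_I\int_\Omega\big(|dU^y_\omega|^2-|dU_\omega|^2\big)(x,t)\,d\mu(\omega)\,dt .
\]
The kernel $k$ is $G$-invariant and integrable in $x$. Since $G$ is unimodular, $\int k(x,y)\,dy=\int k(x,y)\,dx$. The last integral is minus the average energy saved by the replacement. By minimality nothing is saved, for almost every $(\omega,y)$. We conclude by letting $t_0$ and $r$ run over the rationals.
\end{proof}

We call $U$ a \emph{harmonic extension} of $u$. The next lemma plays the role of Stokes' theorem.

\begin{lemma}\label{lem:stokes}
Let $U$ be a harmonic extension. Then $\E|\nabla dU|^2$ is locally integrable on $I$. Let $W_\omega$ be a measurable equivariant family of smooth vector fields on the regular sets, with $|W|\leq C(1+|dU|)|\nabla dU|$, and let $F$ be an invariant function with
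\[
\dv W\geq F\geq-C(1+|dU|^2+|\nabla dU|^2).
\]
Then for all non-negative $\zeta\in C_c^\infty(I)$ we have
\[
\int_I\zeta\,\E F\,dt\leq-\int_I\zeta'\,\E\langle W,\partial_t\rangle\,dt .
\]
In particular, if $W$ is tangent to $X$, then $\E F\leq0$ for almost every $t$.
\end{lemma}

\begin{proof}
The formula of Eells and Sampson \cite{ES64} gives $\frac12\Delta|dU|^2\geq|\nabla dU|^2-\lambda|dU|^2$. We multiply by $\chi^2\vartheta_i^2$, with $\chi\in C_c^\infty(X\times I)$, and integrate by parts. Since $|dU_\omega|$ is locally bounded, the term containing $\nabla\vartheta_i$ tends to zero. The Cauchy--Schwarz inequality and Fatou's lemma give
\[
\int\chi^2|\nabla dU_\omega|^2\leq C\int(\chi^2+|\nabla\chi|^2)|dU_\omega|^2,
\]
with $C$ independent of $\omega$. This proves the first claim. It also shows that $W$ and the negative part of $F$ are integrable on the product of $\Omega$ with any compact set.

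Now multiply $\dv W\geq F$ by $\chi(x)\zeta(t)\vartheta_i$, where $\chi\geq0$ is a test function on $X$ of integral one. We integrate by parts, let $i\to\infty$ and integrate over $\Omega$. The $\mu$-average of the $X$-component of $W$ is a $G$-invariant vector field on each slice, hence it is zero. So the term containing $\nabla\chi$ disappears, and the stated inequality remains.
\end{proof}

\subsection{The Bochner formula}\label{sec:boch}

We regard $\fk$ as a subalgebra of $\mathfrak{so}(\fp)$, endowed with the scalar product $\langle A,B\rangle=-\frac12\tr(AB)$. Let $(A^b)$ be an orthonormal basis of its orthogonal complement $\fk^\perp$. Tensors with the positivity property below were found in \cite{Cor92,MSY93,JY93}. We include a proof of the form we need.

\begin{lemma}\label{lem:pos}
There is $c_1>0$ such that every symmetric endomorphism $S$ of $\fp$ satisfies
\[
\sum_b\tr(A^bSA^bS)\geq c_1\tr(S^2)-(\tr S)^2 .
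\]
\end{lemma}

\begin{proof}
The same sum over an orthonormal basis of $\mathfrak{so}(\fp)$ equals $\tr(S^2)-(\tr S)^2$, as one sees by diagonalizing $S$. Let $(B^a)$ be an orthonormal basis of $\fk$. It suffices to show that the operator $S\mapsto\sum_aB^aSB^a$ has all eigenvalues smaller than $1$. On $\fp\otimes\fp$ this operator is
\[
T=-\sum_aB^a\otimes B^a=\tfrac12\big(\mathrm{Cas}-\mathrm{Cas}\otimes1-1\otimes\mathrm{Cas}\big),
\]
where $\mathrm{Cas}=-\sum_a(B^a)^2$ is the Casimir element. In the tensor product of two irreducible modules with highest weights $\alpha,\alpha'$, the Casimir element is largest on the component of highest weight $\alpha+\alpha'$, where $T=\langle\alpha,\alpha'\rangle$. So it is enough to check that all weights of $\fp\otimes\mathbb C$ have norm smaller than $1$.

An element $B$ of a maximal abelian subalgebra of $\fk$ rotates fixed orthogonal planes of $\fp$ with angular speeds $\alpha_i(B)$. The non-zero weights are the $\pm\alpha_i$, and $|B|^2=\sum_i\alpha_i(B)^2$. Therefore $|\alpha_i|<1$ unless $\fk$ contains an endomorphism of rank two. We now exclude this.

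For $\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$ the speeds are $h_i\pm h_0$, $1\leq i\leq n$. If only one is non-zero, then $h_0=0$ because $n\geq2$. But then the speeds come in equal pairs, a contradiction. For $\mathfrak{spin}(9)$ the eight speeds are $\frac12(h_1\pm h_2\pm h_3\pm h_4)$. Their sum weighted by the product of the three signs vanishes, so again it is impossible that only one is non-zero.

In higher rank, suppose that $B\in\fk$ has rank two. Choose linearly independent commuting vectors $v,w\in\fp$ with $Bv\neq0$. Then $\langle B'v,w\rangle=0$ for all $B'\in\fk$. If $B'$ is a $K$-conjugate of $B$ close to $B$, this says that the projections of $v$ and $w$ to the plane rotated by $B'$ are proportional. Thus $B'w=c(B')B'v$ for a scalar $c(B')$, and
\[
0=\langle[B,B']v,w\rangle=\big(c(B')-c(B)\big)\langle Bv,B'v\rangle .
\]
So $c$ is constant near $B$. By analyticity, all conjugates of $B$ annihilate the non-zero vector $w-c(B)v$. Their common kernel is a proper non-zero $K$-invariant subspace, contradicting the irreducibility of $\fp$.
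\end{proof}

Let $(e_i)$ be an orthonormal basis of a tangent space of $X$. For a linear map $\xi$ from this space to a tangent space of $\calX$, write $\xi_i=\xi(e_i)$ and define
\begin{gather*}
N(\xi)_{ijk}=R(\xi_i,\xi_j)\xi_k-\xi\big(R^X(e_i,e_j)e_k\big),\\
P(\xi)=\sum_{i,j}\|[\xi_i,\xi_j]\|^2,\qquad P^\perp(\xi)=\sum_b\Big\|\sum_{i,j}A^b_{ij}[\xi_i,\xi_j]\Big\|^2 .
\end{gather*}
The tensor $Q_{ijkl}=\sum_bA^b_{ij}A^b_{kl}$ is $K$-invariant, so it defines a parallel tensor on $X$. We also put
\[
\Phi^0(\xi)_{ijk}=\delta_{ik}\xi_j-\delta_{jk}\xi_i,\qquad\Phi^\perp(\xi)_{ijk}=\sum_lQ_{ijkl}\xi_l .
\]
By \eqref{eq:curv}, all these expressions are built from parallel tensors which are invariant under $G$ and $\Isom(\calX)$. The curvature of $X$ takes values in $\fk$, so $\sum_{i,j}A^b_{ij}R^X(e_i,e_j)=0$. Moreover $\sum_iR^X(e_i,e_j)e_i=\lambda e_j$. It follows that
\begin{equation}\label{eq:pair}
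\langle N(\xi),\Phi^0(\xi)\rangle=2\big(P(\xi)-\lambda|\xi|^2\big),\qquad\langle N(\xi),\Phi^\perp(\xi)\rangle=P^\perp(\xi).
\end{equation}

Let $u$ be a smooth map and write $u_{jk}=\nabla du(e_j,e_k)$. The Ricci identity reads $\nabla_iu_{jk}-\nabla_ju_{ik}=N(du)_{ijk}$. If $\Phi_{ijk}$ is antisymmetric in $i,j$, the vector field $W_\Phi=\sum\langle u_{jk},\Phi(du)_{ijk}\rangle e_i$ therefore satisfies
\begin{equation}\label{eq:div}
\dv W_\Phi=\tfrac12\langle N(du),\Phi(du)\rangle+\sum_{i,j,k}\langle u_{jk},\nabla_i\Phi(du)_{ijk}\rangle .
\end{equation}

\begin{prop}\label{prop:boch}
There is a constant $C$, depending only on $G$, such that every harmonic extension satisfies
\[
\int_{-1/2}^{1/2}\calB(u^t)\,dt\leq C\calK,\qquad\E P^\perp(du^t)\leq C\calB(u^t)\quad\text{for almost every }t .
\]
\end{prop}

\begin{proof}
Apply \eqref{eq:div} to the slices $u^t$, with $\Phi=\Phi^\perp$. The last term is $\sum Q_{ijkl}\langle u_{jk},u_{il}\rangle$. By Lemma \ref{lem:pos}, applied to each coordinate of $\nabla du^t$, it is at least $c_1|\nabla du^t|^2-|\tr\nabla du^t|^2$. Lemma \ref{lem:stokes} gives, for almost every $t$,
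\begin{equation}\label{eq:mats}
\tfrac12\E P^\perp(du^t)+c_1\calB(u^t)\leq\E|\tr\nabla du^t|^2 .
\end{equation}
This implies the second claim.

Since $U$ is harmonic and $\partial_t$ is parallel, we have $\tr\nabla du^t=-\nabla_t\partial_tU$ and $\frac12\Delta|\partial_tU|^2\geq|\nabla\partial_tU|^2$. We apply Lemma \ref{lem:stokes} to $W=\frac12\nabla|\partial_tU|^2$ with a test function $\zeta^2$. The Cauchy--Schwarz inequality gives
\[
\int_I\zeta^2\,\E|\nabla\partial_tU|^2\,dt\leq4\int_I(\zeta')^2\,\E|\partial_tU|^2\,dt .
\]
Taking $\zeta=1$ on $[-1/2,1/2]$ and using \eqref{eq:mats}, we obtain the first claim.
\end{proof}

\subsection{Quantization of the energy}\label{sec:quant}

We begin with a stability property of representations. Let $\fu=\fk\oplus i\fp$ be the compact dual of $\fg$. Let $\fh$ be the Lie algebra of skew-Hermitian Hilbert--Schmidt operators on $\calH\otimes\mathbb C$, with the Hilbert--Schmidt norm.

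A representation of $\fu$ by bounded skew-adjoint operators integrates to a compact group. Hence it is a Hilbert sum of irreducible representations, whose highest weights are bounded in terms of the operator norms. If the operators are Hilbert--Schmidt, only finitely many summands are non-trivial. We call their sum the \emph{support} of the representation.

\begin{lemma}\label{lem:stab}
For a linear map $\phi:\fu\to\fh$, let $\delta(\phi)$ be the norm of the bilinear map $\phi([a,b])-[\phi a,\phi b]$, and let $d(\phi)$ be the distance from $\phi$ to the set of homomorphisms. For every $L$ there is $C$ such that $d(\phi)\leq C\delta(\phi)$ whenever $|\phi|\leq L$.
\end{lemma}

\begin{proof}
We first show that $d(\phi_n)\to0$ if $|\phi_n|\leq L$ and $\delta(\phi_n)\to0$. It suffices to prove this along every non-principal ultrafilter. On the ultrapower of $\calH\otimes\mathbb C$ the $\phi_n$ define a representation $\phi_\infty$. Its operators are Hilbert--Schmidt, because finite orthonormal systems lift to orthonormal systems. Lifting an orthonormal basis of its support, we obtain homomorphisms $\psi_n:\fu\to\fh$ of constant norm whose ultraproduct is also $\phi_\infty$. So $r_n=\phi_n-\psi_n$ tends to zero in operator norm. Now
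\[
r_n([a,b])=[r_na,\phi_nb]+[\psi_na,r_nb]+O(\delta(\phi_n)),
\]
and the right-hand side tends to zero in Hilbert--Schmidt norm. As $\fu=[\fu,\fu]$, this proves the claim.

Now let $\delta=\delta(\phi)$ be small, so that $d=d(\phi)$ is small. Choose a homomorphism $\psi$ such that $r=\phi-\psi$ has norm at most $2d$. Then $|\partial r|\leq C(\delta+d^2)$, where $\partial$ is the Chevalley--Eilenberg differential of the module $(\fh,\mathrm{ad}\circ\psi)$. This module is a Hilbert sum of irreducible modules from a finite list depending only on $L$. By Whitehead's lemma, each of them has vanishing first cohomology. Hence there is $b\in\fh$ with
\[
|b|\leq Cd,\qquad|r-[\psi(\cdot),b]|\leq C(\delta+d^2).
\]
Comparing $\phi$ with $e^{-b}\psi e^b$ gives $d\leq C(\delta+d^2)$, and so $d\leq2C\delta$. If $\delta$ is not small, we compare $\phi$ with the zero homomorphism.
\end{proof}

Let $a_0\in\fp$ be the neutral element of an $\mathfrak{sl}_2$-triple of $\fg$, and put $c_X=\dim X/|a_0|^2$. We introduce the corrected energy density
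\[
e(\xi)=2|\xi|^2-P(\xi)/\lambda .
\]

\begin{lemma}\label{lem:point}
In the Riemannian case, for every $L$ there is $C$ such that
\[
\dist\big(e(\xi),c_X\Z\big)\leq C\big(P^\perp(\xi)+|N(\xi)|^2\big)\qquad\text{whenever }|\xi|\leq L .
\]
If $\xi:\fp\to T_{\Id}\calP$ and $N(\xi)=0$, then $\xi$ extends to a representation of $\fg$ with finite dimensional support.
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\xi$ maps $\fp$ to $T_{\Id}\calP$. Put $\delta^2=P^\perp(\xi)+|N(\xi)|^2$. The map $B\mapsto\sum B_{ij}[e_i,e_j]$ from $\mathfrak{so}(\fp)$ to $\fk$ is onto, with kernel $\fk^\perp$. So we can extend $\xi$ to a linear map $\phi$ on $\fg$ by
\[
\phi\Big(\sum B_{ij}[e_i,e_j]\Big)=\sum B_{ij}[\xi_i,\xi_j]\qquad(B\in\fk\subset\mathfrak{so}(\fp)).
\]
We claim that $\phi([a,b])=[\phi a,\phi b]+O(\delta)$. On $\fp\times\fp$ this follows from the definition of $P^\perp$. On $\fk\times\fp$ it then follows from the definition of $N$, and on $\fk\times\fk$ from the Jacobi identity. If $N(\xi)=0$, then $\delta=0$ by \eqref{eq:pair}, and the last assertion of the lemma follows.

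The complexification of $\phi$ maps $\fu$ to $\fh$. By Lemma \ref{lem:stab}, $\xi$ is at distance $O(\delta)$ from the restriction $\xi^0$ to $\fp$ of a representation of $\fg$ with finite dimensional support, where the operators $\xi^0(a)$ are Hermitian. The quadratic form $\|\xi^0(a)\|^2$ is $K$-invariant, and $\xi^0(a_0)$ has integer eigenvalues. Hence $|\xi^0|^2=c_X\tr(\xi^0(a_0)^2)\in c_X\Z$.

The formulas for $P$ and $e$ make sense for Hermitian operators. Since $N(\xi^0)=0$,
\[
dP_{\xi^0}(\xi')=4\sum_{i,j}\langle R(\xi^0_i,\xi^0_j)\xi^0_i,\xi'_j\rangle=4\lambda\langle\xi^0,\xi'\rangle .
\]
In particular $P(\xi^0)=\lambda|\xi^0|^2$. So $\xi^0$ is a critical point of the continuous polynomial $e$, with critical value $|\xi^0|^2$. Taylor's formula gives $e(\xi)=|\xi^0|^2+O(\delta^2)$.
\end{proof}

\begin{prop}\label{prop:quant}
For every $L$ there is $C$ such that, for every harmonic extension and almost every $t$ with $\calE(u^t)\leq L^2$,
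\[
\dist\big(\calE(u^t),c_X\Z\big)\leq C\calB(u^t).
\]
If $\calX$ is a building, then $\calE(u^t)\leq C\calB(u^t)$.
\end{prop}

\begin{proof}
We write $\xi=du^t$, $\calE=\calE(u^t)$ and $\calB=\calB(u^t)$. For a building we take $\Phi=-\Phi^0$ in \eqref{eq:div}. By \eqref{eq:pair} we have $\dv W_\Phi\geq\lambda|\xi|^2-C|\nabla\xi|^2$, and Lemma \ref{lem:stokes} gives the claim.

Consider the Riemannian case. Let $F$ be an invariant function on $\Omega\times X$, locally Lipschitz on $X$, with $\E F^2<\infty$ and $|\nabla F|\leq C|\nabla\xi|$. Put $\phi=F(\cdot,o)$. Integration along geodesics gives $\|\pi(g)\phi-\phi\|_2^2\leq C|g|^2\calB$. By Theorem \ref{thm:decay},
\begin{equation}\label{eq:var}
\Var F:=\E(F-\E F)^2\leq C\calB .
\end{equation}
We apply this to $F=|\xi|$, whose mean is at most $L$. Where $|\xi|>L+1$ we have $|\xi|\leq(L+1)(|\xi|-\E|\xi|)$. Hence
\begin{equation}\label{eq:tail}
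\E\big[(1+|\xi|^2)\,1_{\{|\xi|>L+1\}}\big]\leq C\calB .
\end{equation}

Let $\chi=\chi(|\xi|)\in[0,1]$ be a smooth cut-off, equal to $1$ for $|\xi|\leq L+1$ and to $0$ for $|\xi|\geq L+2$. The maps $\Phi=\chi N$ and $\Phi=\pm\chi\Phi^0$ are bounded and Lipschitz in $\xi$. For each of them the last term of \eqref{eq:div} is therefore $O(|\nabla\xi|^2)$. Lemma \ref{lem:stokes} and \eqref{eq:pair} give
\begin{equation}\label{eq:two}
\E\big[\chi|N(\xi)|^2\big]\leq C\calB,\qquad\big|\E\big[\chi\,(P(\xi)-\lambda|\xi|^2)\big]\big|\leq C\calB .
\end{equation}

Set $\Theta=\chi\,e(\xi)$. We have the three estimates
\[
|\E\Theta-\calE|\leq C\calB,\qquad\E\dist(\Theta,c_X\Z)\leq C\calB,\qquad\Var\Theta\leq C\calB .
\]
The first follows from \eqref{eq:tail} and the second part of \eqref{eq:two}. The second follows from Lemma \ref{lem:point}, together with Proposition \ref{prop:boch}, \eqref{eq:tail} and the first part of \eqref{eq:two}. The third is \eqref{eq:var}. Finally, Taylor's formula for $S(x)=\sin(\pi x/c_X)$ at the point $\E\Theta$ yields
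\[
|S(\E\Theta)|\leq\E|S(\Theta)|+C\Var\Theta\leq C\calB .
\]
Since $|S(x)|$ is comparable to $\dist(x,c_X\Z)$, the proposition follows.
\end{proof}

\subsection{Proof of geometric superrigidity}\label{sec:pfgeo}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Let $\calE_0$ be the infimum of the energies of all equivariant families. It is finite by Lemma \ref{lem:finite}. Consider a family $u$ with excess $y=\calE(u)-\calE_0\leq1$, and a harmonic extension of it. Put $y(t)=\calE(u^t)-\calE_0\geq0$. By \eqref{eq:cyl},
\begin{equation}\label{eq:exc}
\calK+\int_Iy(t)\,dt\leq2y .
\end{equation}
By Chebyshev's inequality and Proposition \ref{prop:boch}, there is a positive measure set of $t\in(-1/2,1/2)$ with $y(t)\leq6y$ and $\calB(u^t)\leq C\calK$. For almost every such $t$, Proposition \ref{prop:quant} with $L^2=\calE_0+6$ gives
\[
\dist\big(\calE_0+y(t),c_X\Z\big)\leq C_1\calK\leq2C_1y,
\]
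where $C_1\geq1$ does not depend on $u$. As $y$ can be taken arbitrarily small, $\calE_0\in c_X\Z$. For a building we get $\calE_0=0$ in the same way.

Suppose now that in addition $6y\leq c_X/2$. Then the last display reads $y(t)\leq C_1\calK$. If $C_1\calK\leq y/2$, we have found a slice with $y(t)\leq y/2$. Otherwise \eqref{eq:exc} provides a slice with
\[
y(t)\leq y-\calK/2\leq\big(1-\tfrac1{4C_1}\big)y .
\]
In both cases, using \eqref{eq:cyl} again, we obtain an equivariant family $u'$ such that
\[
\calE(u')-\calE_0\leq\big(1-\tfrac1{4C_1}\big)y,\qquad D(u,u')^2\leq2\calK\leq4y .
\]
Iterating this construction produces a Cauchy sequence for $D$ whose energies tend to $\calE_0$. By lower semicontinuity its limit $u$ has energy $\calE_0$.

If $\calX$ is a building, then $\calE(u)=0$ and almost every $u_\omega$ is constant. In the Riemannian case, \eqref{eq:exc} shows that a harmonic extension of $u$ has $\calK=0$. So $u=u^t$ is a family of smooth maps, and $\calB(u)=0$ by Proposition \ref{prop:boch}. Hence almost every $u_\omega$ is totally geodesic. By continuity, the equivariance holds at every point of $X$.
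\end{proof}

\section{Consequences of geometric superrigidity}\label{sec:cons}

It remains to translate Theorem \ref{thm:geo} into a statement about cohomology classes of cocycles. The three Archimedean situations can be treated together.

\begin{itemize}
\item[(a)] A real reductive group $H$ can be realized as a subgroup of $\GL_d(\R)$ stable under transposition. We take $\calX=H\cdot\Id$.
\item[(b)] For $H=\PU(p,\infty)$ we take $\calX=\calX(p,\infty)$. This is the orbit of $\Id$ under $\mathrm U(p,\infty)$, acting on the underlying real Hilbert space \cite[Section 2.2]{DLP}. The real and quaternionic cases are identical.
\item[(c)] For $H=\GL_{\mathrm{HS}}(\calH)$ we take $\calX=\calP$.
\end{itemize}

In (b) and (c) the Borel structure of $H$ comes from the strong operator topology. In each case $\calX$ is a closed totally geodesic subspace of $\calP$, on which $H$ acts transitively. The stabilizer of $\Id$ consists of (classes of) Hilbert space isometries.

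\begin{lemma}\label{lem:orbits}
The totally geodesic maps $X\to\calX$ form countably many $H$-orbits. Each orbit contains a map $u^0$ with $u^0(o)=\Id$ and $u^0(gx)=\rho(\tilde g)u^0(x)$. Here $\rho:\widetilde G\to H$ is induced by a representation with finite dimensional support, and it commutes with the pointwise stabilizer of $u^0(X)$.
\end{lemma}

\begin{proof}
By transitivity we may assume that $u^0(o)=\Id$. The Ricci identity gives $N(du^0_o)=0$. By Lemma \ref{lem:point}, $du^0_o$ extends to a representation of $\fg$ with finite dimensional support. It is compatible with the Cartan involutions and integrates to the required $\rho$. An element fixing $u^0(X)$ pointwise is represented by a Hilbert space isometry commuting with $du^0_o(\fp)$. As $\fp$ generates $\fg$, it commutes with $\rho$.

In cases (b) and (c), an element of the stabilizer of $\Id$ moves the support into the span of finitely many vectors of a fixed orthonormal basis. This reduces countability to case (a). There, Whitehead's lemma shows that nearby homomorphisms from $\fg$ to the Lie algebra of $H$ are conjugate. If both are compatible with the Cartan involutions, the positive part of the conjugating element centralizes the first one, so they are conjugate under the stabilizer of $\Id$. Thus the orbits are open in a separable space, and there are countably many.
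\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:alg} and \ref{thm:red}]
We start with Theorem \ref{thm:alg}(i). As a closed subgroup of $\mathrm{SL}_{d+1}(k)$, the group $H$ acts properly on a locally finite Euclidean building $\calX$. Theorem \ref{thm:geo} gives points $u_\omega\in\calX$ with $u_{\gamma\omega}=\sigma(\gamma,\omega)u_\omega$. The quotient $H\backslash\calX$ is a separable metric space. By ergodicity almost all the $u_\omega$ lie in one orbit, say $u_\omega=\phi(\omega)x_0$ with $\phi$ measurable. The cocycle $\phi(\gamma\omega)^{-1}\sigma(\gamma,\omega)\phi(\omega)$ takes values in the compact stabilizer of $x_0$.

In cases (a), (b) and (c), let $u_\omega$ be given by Theorem \ref{thm:geo}. By Lemma \ref{lem:orbits}, the map $u_\omega\circ\gamma^{-1}$ lies in the $H$-orbit of $u_\omega$. Hence so does $u_{\gamma\omega}=\sigma(\gamma,\omega)\circ u_\omega\circ\gamma^{-1}$. By ergodicity, almost all the $u_\omega$ lie in the orbit of a single map $u^0$ as in Lemma \ref{lem:orbits}. The von Neumann selection theorem gives a measurable $\phi:\Omega\to H$ with $u_\omega=\phi(\omega)u^0$. The cocycle $\sigma'(\gamma,\omega)=\phi(\gamma\omega)^{-1}\sigma(\gamma,\omega)\phi(\omega)$ satisfies
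\[
\sigma'(\gamma,\omega)u^0(x)=u^0(\gamma x)=\rho(\tilde\gamma)u^0(x)\qquad(x\in X).
\]
So $\sigma'(\gamma,\omega)\in\rho(\tilde\gamma)C$, where $C$ is the pointwise stabilizer of $u^0(X)$.

In case (a) the group $C$ is compact, which proves Theorem \ref{thm:alg}(ii). Cases (b) and (c) give the first assertion of Theorem \ref{thm:red}. In case (b), consider the sum of the support of $\rho$ and of the positive $p$-plane corresponding to $\Id$. It has signature $(p,q)$ with $q<\infty$, and both $\rho$ and $C$ preserve it. So $\sigma$ is finitely reducible.

Finally, under the hypotheses of Theorem \ref{thm:alg}(iii) the group $\rho(\widetilde G)C$ is Zariski dense. It normalizes $d\rho(\fg)$, which is therefore an ideal of the Lie algebra of $H$. This ideal is non-zero, since a compact subgroup cannot be Zariski dense in the non-compact group $H$. Hence $\rho(\widetilde G)$ is the identity component of $H$, whose centralizer is trivial. So $C$ is trivial and $\rho$ kills the centre of $\widetilde G$. Thus $\rho$ descends to $G$ and $\sigma'(\gamma,\omega)=\rho(\gamma)$.
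\end{proof}

\begin{oss}
We do not know whether the exponents $4$ and $12$ of Theorem \ref{thm:int} are optimal. In rank one the proof only uses Lemma \ref{lem:sphere} and the estimate of Theorem \ref{thm:decay}, with some $\theta>1$, on the functions of mean zero in $L^2(\Omega)$. So it also gives $L^s$-integrability for $s<2n$ over the actions of $\PU(n,1)$, $n\geq2$, for which this representation is tempered. It does not apply to general actions of complex hyperbolic groups.
\end{oss}

\begin{thebibliography}{MSY93}

\bibitem[BFS13]{BFS13} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013).

\bibitem[Cor92]{Cor92} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992).

\bibitem[CZ94]{CZ94} K. Corlette and R. J. Zimmer, \emph{Superrigidity for cocycles and hyperbolic geometry}, Internat. J. Math. \textbf{5} (1994).

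\bibitem[Cow79]{Cow79} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979.

\bibitem[Duc15]{Duc15} B. Duchesne, \emph{Superrigidity in infinite dimension and finite rank via harmonic maps}, Groups Geom. Dyn. \textbf{9} (2015).

\bibitem[DLP]{DLP} B. Duchesne, J. L\'ecureux and M. B. Pozzetti, \emph{Boundary maps and maximal representations on infinite dimensional Hermitian symmetric spaces}, arXiv:1810.10208.

\bibitem[ES64]{ES64} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964).

\bibitem[FH06]{FH06} D. Fisher and T. Hitchman, \emph{Cocycle superrigidity and harmonic maps with infinite-dimensional targets}, Int. Math. Res. Not. (2006).

\bibitem[FM03]{FM03} D. Fisher and G. A. Margulis, \emph{Local rigidity for cocycles}, Surv. Differ. Geom. \textbf{8}, International Press, 2003.

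\bibitem[Fur11]{Fur11} A. Furman, \emph{A survey of measured group theory}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[Gro91]{Gro91} M. Gromov, \emph{Foliated Plateau problem, II: harmonic maps of foliations}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem[GS92]{GS92} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[Haj96]{Haj96} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. \textbf{5} (1996).

\bibitem[JY93]{JY93} J. Jost and S.-T. Yau, \emph{Harmonic maps and superrigidity}, Proc. Sympos. Pure Math. \textbf{54}, Part 1, Amer. Math. Soc., 1993.

\bibitem[KS93]{KS93} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993).

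\bibitem[Kos69]{Kos69} B. Kostant, \emph{On the existence and irreducibility of certain series of representations}, Bull. Amer. Math. Soc. \textbf{75} (1969).

\bibitem[Lar07]{Lar07} G. Larotonda, \emph{Nonpositive curvature: a geometrical approach to Hilbert--Schmidt operators}, Differential Geom. Appl. \textbf{25} (2007).

\bibitem[Mar91]{Mar91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mat62]{Mat62} Y. Matsushima, \emph{On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces}, Ann. of Math. \textbf{75} (1962).

\bibitem[MSY93]{MSY93} N. Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. \textbf{113} (1993).

\bibitem[Mon06]{Mon06} N. Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[Mon20]{Mon20} N. Monod, \emph{Notes on functions of hyperbolic type}, Bull. Belg. Math. Soc. Simon Stevin \textbf{27} (2020).

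\bibitem[MP14]{MP14} N. Monod and P. Py, \emph{An exotic deformation of the hyperbolic space}, Amer. J. Math. \textbf{136} (2014).

\bibitem[Pan89]{Pan89} P. Pansu, \emph{Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e 1}, Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989).

\bibitem[SSa]{SS22} F. Sarti and A. Savini, \emph{Superrigidity of maximal measurable cocycles of complex hyperbolic lattices}, arXiv:2002.03628.

\bibitem[SSb]{SS} F. Sarti and A. Savini, \emph{Boundary maps and reducibility for cocycles into the isometries of CAT(0)-spaces}, arXiv preprint, 2020.

\bibitem[Sim83]{Sim83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983).

\bibitem[Stu03]{Stu03} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. \textbf{338}, Amer. Math. Soc., 2003.

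\bibitem[Zim80]{Zim80} R. J. Zimmer, \emph{Strong rigidity for ergodic actions of semisimple Lie groups}, Ann. of Math. \textbf{112} (1980).

\bibitem[Zim84]{Zim84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
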